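# The extended phase of a 3D loop model at arbitrary fugacity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study completely packed oriented loops with fugacity $n$ on the three-dimensional K lattice, a discretisation of the $CP^{n-1}$ $\sigma$ model. Simulations indicate a transition from short to extended loops as the probability $p$ of going straight at a node is increased. We prove that both phases exist for every real $n>0$. At large $n$, loops are short when $1-p\ge 40\,n^{-1/3}$ and extended when $1-p\le c/(n\ln^{121}n)$. For integer $n\ge2$ the $SU(n)$ order parameter vanishes in the first regime and is close to saturation in the second. The main tool is a negative correlation inequality for networks conditioned to have no closed loops, which can be applied at any fugacity.

## I. Introduction

The subject of this paper is the phase diagram of a model of completely packed loops in three dimensions. Nahum, Chalker, Serna, Ortuño and Somoza [1] related loop models on two lattices of Cardy [2] to $CP^{n-1}$ $\sigma$ models, with infinite loops representing broken symmetry. On the K lattice they asserted that a transition to an extended phase occurs for all $n$, and supported this by simulations at integer $n\le10$. Our aim is to prove it, with bounds on the position of the phase boundary. The results are stated in Sec. II.

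Later work has examined the order of the transition in other discretisations of the $\sigma$ model [3]. The existence of the extended phase on the K lattice has, to our knowledge, no published proof. A recent numerical study at $n=1$ leaves it open [4]. For $n\ne1$ there is the further difficulty that the fugacity couples distant nodes.

Long loops have been established in other models by reflection positivity [5]. The closest results, however, concern the interchange process. Elboim and Sly [6] obtained infinite cycles in dimension $d\ge5$. For $d\ge3$, a preprint of OpenAI [7] treats loop weight two, which is the quantum Heisenberg ferromagnet, and Klippel [8] treats loop weight one. We take a central idea from Ref. [7]: mark some points, expose the loops that miss them, and use a determinant identity (see also Ref. [9]) to replace the remaining strands by a Markov chain. Both Refs. [7] and [8] combine this with an induction on the marked points, and with a negative correlation inequality proved at their particular loop weight.

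We proceed differently. In Sec. III we show that negative correlation holds *after* the exposure, where the fugacity has dropped out. In Sec. IV we show that few distinct loops meet a given region, so that all of them can be marked at small cost. In Sec. V we combine these facts with a multiscale argument that tests a region crowded with closed loops only at its boundary, from which the Markov chain can escape. The short-loop phase is treated in Sec. VI.

## II. Model

### A. Lattice and weights

The nodes of the K lattice are the points of $\mathbb Z^3$ whose coordinates do not all have the same parity. A line parallel to the $x$ axis is present when $y+z$ is odd, and has direction $(-1)^y$. The other lines follow by cyclic permutation of the coordinates. Links are the unit steps along lines, oriented from tail to head.

Each node lies on two lines. It is either *straight*, or a *turn* at which the two strands exchange lines. Let $\mathbb P$, with expectation $\mathbb E$, make the nodes independently straight with probability $p$ and turns with probability $q=1-p$. The loop model is

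$$\mu\;\propto\;\mathbb P\prod_{\text{closed loops }\gamma}w(\gamma),\qquad w(\gamma)=n. \tag{1}$$

It will be useful to allow other weights $w$. We write $|\gamma|$ for the length of a loop.

We use tori of even side $L$, and also open boxes $\Lambda=[0,L)^3$. In an open box, strands that reach the boundary are not closed and have weight one.

### B. Phases

Put $t=\lceil\ln(1/q)\rceil$.

**Theorem 1.** *There is an absolute constant $q_0>0$ such that the following hold for every real $n>0$.*

*(a) Suppose that $0<q\le q_0$ and $\max(n,n^{-1})\,q\,t^{121}\le1$. Then on every torus, and for every $r\ge1$, the mean fraction of links on loops of length at most $r$ is at most*
$$\frac1t+C(n,p)\,\frac rL .$$
*The same is true for arbitrary weights $w(\gamma)$ lying between $1$ and $n$.*

*(b) Suppose that $p\le q\min(n,n^{1/3})/40$. Then, on all sufficiently large tori, the length of the loop through a given link has an exponential tail, uniformly in $L$.*

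In case (a), a fraction at least $1-1/t$ of the links therefore lie on infinite strands in any infinite-volume limit. We have not optimised the exponent 121.

For integer $n\ge2$, give each loop one of $n$ colours. Following Ref. [1], apply a field that multiplies the weight by $e^h$ for each link of colour 1. The total number of links is fixed, so this is equivalent to taking $w(\gamma)=1+(n-1)e^{-h|\gamma|}$. If $\rho_1$ is the mean fraction of links of colour 1, the order parameter is

$$\mathcal M_L(h)=\frac{n\rho_1-1}{n-1}=\Big\langle\frac{1-e^{-h|\gamma|}}{w(\gamma)}\Big\rangle , \tag{2}$$

where $\gamma$ is the loop through a uniformly chosen link. Part (a) gives

$$\liminf_{L\to\infty}\mathcal M_L(h)\ge1-1/t\qquad\text{for every }h>0,$$

so the symmetry is spontaneously broken. In case (b) we show in Sec. VI that $\limsup_L\mathcal M_L(h)=O(h)$.

### C. Cubes and segments

Let $m=t^{40}$, and let $R$ be the least multiple of $2m$ with $qR\ge t^2$. Then $qR\le2t^2$. Throughout, $C$ denotes absolute constants, and $q_0$ is small enough that $t$ exceeds any absolute constant required.

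Tile space by *cubes* of side $R$, assigning each link to the cube that contains its head. The $R$ links of one line in one cube form a *segment*, and a cube has $3R^2/2$ segments. Two cubes are adjacent if they share a face.

Part (a) will follow from a statement about open boxes.

**Proposition 2.** *Let $q\le q_0$ and let $L$ be a multiple of $R$. Suppose that $n_-\le w(\gamma)\le n_+$, where $n_-\le1\le n_+$ and $\nu=n_+/n_-$ satisfies $\nu qt^{121}\le3$. Then in the open box the mean fraction of links on closed loops is at most $1/t$.*

These hypotheses are in force in Secs. IV and V A–C. They imply $e\nu\le e^t$.

## III. Networks without closed loops

### A. An equivalent Markov chain

A *network* is a finite directed graph in which each node has either one incoming and one outgoing link, or two of each. Nodes of the second kind independently take their two pairings with probabilities $p_v$ and $1-p_v$. Links with no tail are *sources*, and links with no head are *sinks*.

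Let $Z$ be the probability that there is no closed loop. If $Z>0$, let $\mathbb P_0$ be the law conditioned on that event, and let $\sigma(a)$ be the sink reached from a source $a$.

Consider also the Markov chain on links that resamples the pairing at each visit to a node and stops at a sink. Let $P$ be its transition matrix, with zero rows at the sinks, and put $G=(1-P)^{-1}$. The next lemma is a form of the identity used in Ref. [7].

**Lemma 3.** *We have $Z=\det(1-P)$. If $Z>0$, then for every function $F$ supported on the sinks, every source $a$ and every link $x$,*

$$\mathbb E_0F(\sigma(a))=(GF)(a),\qquad \sum_{\text{sources }c}G(c,x)=1. \tag{3}$$

*Proof.* At a node with incoming links $i,i'$ and outgoing links $o,o'$, changing $p_v$ by $s$ adds the rank-one matrix

$$s\,(e_i-e_{i'})(e_o-e_{o'})^{\mathsf T} \tag{4}$$

to $P$. Hence both $\det(1-P)$ and

$$\det\begin{pmatrix}1-P&-F\\ e_a^{\mathsf T}&0\end{pmatrix}$$

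are affine in each $p_v$. Each therefore equals its average over deterministic pairings. For a pairing with a closed loop both vanish, because the rows belonging to that loop sum to zero. Otherwise they equal $1$ and $F(\sigma(a))$. When $1-P$ is invertible the second determinant is $\det(1-P)\,(GF)(a)$, and this proves the first two claims.

The columns of $P$ sum to zero at sources and to one elsewhere, which gives the sum rule. ∎

### B. Negative correlations

**Lemma 4.** *Suppose that $Z>0$ and $F\ge0$. For every set $A$ of sources,*

$$\mathbb E_0\prod_{a\in A}F(\sigma(a))\le\prod_{a\in A}(GF)(a).$$

*Proof.* By continuity we may take $F>0$ on the sinks. We use induction on $|A|$, the empty case being trivial. Write $u=GF$, and regard

$$\Phi=Z\,\mathbb E_0\prod_{a\in A}F(\sigma(a))-Z\prod_{a\in A}u(a)$$

as a function of the parameters $p_v\in[0,1]$, with $\Phi=0$ where $Z=0$. It is continuous, and its first term is affine in each $p_v$.

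Suppose that its maximum is positive. Call a node *undecided* if $0<p_v<1$, and choose a maximiser with the fewest undecided nodes. Let $a$ minimise $u$ over $A$, and follow the strand from $a$ through decided nodes. If it reaches a sink, then $F(\sigma(a))=u(a)$ is constant, and induction gives $\Phi\le0$.

Otherwise it reaches an undecided node $v$ along a link $i$. That link can be reached only along this path. Thus $G(a,i)=1$, and $G(c,i)=0$ for all other sources $c$. Put $\beta_c=G(c,i')$ and $\delta=u(o)-u(o')$. By the Sherman–Morrison formula there is a constant $\kappa$ such that, with $y=s/(1-\kappa s)$, the change (4) acts as

$$Z\to(1-\kappa s)Z,\qquad u(a)\to u(a)+y\delta(1-\beta_a),\qquad u(c)\to u(c)-y\delta\beta_c\quad(c\ne a).$$

Set $B_0=(1-\beta_a)/u(a)$ and $B=\sum_{c\in A\setminus a}\beta_c/u(c)$. The sum rule in (3) and the choice of $a$ give $0\le B\le B_0$. The second derivative of $Z\prod u$ at $s=0$, divided by its value, is

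$$\delta^2\Big[(B_0-B)^2-B_0^2-\sum_{c\in A\setminus a}\frac{\beta_c^2}{u(c)^2}\Big]\le-\delta^2B^2 .$$

If $\delta B\neq0$, then $\Phi$ has positive second derivative at an interior maximum, which is impossible.

If $\delta B=0$, then $u(c)$ is independent of $p_v$ for $c\in A\setminus a$, while $Zu(a)$ is affine in $p_v$. So $\Phi$ is affine in $p_v$, and hence constant. Setting $p_v=0$ gives a maximiser with fewer undecided nodes, a contradiction. ∎

## IV. The number of loops in a region

Fix $J\ge1$ and a union $U$ of at most $7J$ cubes of $\Lambda$. Let $N$ be the number of closed loops that visit a node of $U$, and put

$$k=JR^2t^{-57}.$$

Cutting the segments at their turns divides them into nonempty pieces, which we call *runs*. The following argument counts splits and merges, in the spirit of the theory of random transpositions [10].

**Lemma 5.** *Fix the states of the nodes outside $U$ arbitrarily, and let $z=e\nu$. Then $\mathbb E z^N\le e^{k/4}$.*

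*Proof.* Let $M=t^{61}$, and let $N_s\le11JR^2$ be the number of segments in $U$. We reveal the nodes of $U$ in two stages, treating unrevealed nodes as straight.

*First stage.* Initially each closed loop meets $U$ in a union of whole segments. As long as a closed loop with fewer than $M$ segments crosses a different strand at an unrevealed node of $U$, reveal that node. A turn merges the two strands. So closed loops remain unions of whole segments, and at most $N_s$ turns are found.

At the end of this stage, let $Y$ be the number of closed loops that meet $U$ in fewer than $M$ segments but at least one. Consider the graph whose vertices are the segments of $U$ and whose edges are the true turns. Each of the $Y$ loops contains a component of this graph with fewer than $M$ vertices.

Such a component, with $j$ vertices, has a spanning tree of $j-1$ turns. There are at most $N_s(eR)^{j-1}$ possible trees, since each segment crosses $R$ others. Also, at least $j(R-M)$ nodes lead out of the component, and all are straight. Each of these nodes is shared by at most two components, and $(R-M)/2\ge R/3$. Expanding over families of components therefore gives

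$$\mathbb Ez^Y\le\exp\Big(zN_s\sum_{j\ge1}(eRq)^{j-1}p^{jR/3}\Big)\le\exp\big(2zN_se^{-t^2/3}\big).$$

*Second stage.* Give each unrevealed node a Poisson clock of rate $\lambda=-\ln p\le2q$. The node becomes a turn when its clock first rings in the time interval $[0,1]$. Let $N_r$ be the current number of runs in $U$, and $\rho(\gamma)$ the number of them on $\gamma$. Put

$$\Psi=\sum_{\gamma}\big(1-\rho(\gamma)/M\big)_+,$$

where the sum is over closed loops meeting $U$. Then $N\le\Psi+N_r/M$. At time zero, $\Psi\le Y$ and $N_r\le3N_s$.

Call a straight node of $U$ a *contact* if one of the two runs through it is among the $M$ runs that follow the other along a strand. Two runs cross at most once, so there are at most $MN_r$ contacts.

A new turn raises $N_r$ by at most two. If it involves different strands, it cannot raise $\Psi$. If it involves one strand twice, it splits off a closed loop and raises $\Psi$ by at most one. In that case it does not raise $\Psi$ unless it is a contact, since otherwise each new closed loop has at least $M$ runs.

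Now define

$$W_s=z^{\Psi}e^{a(s)N_r},\qquad a(s)=\frac{\ln z}{M}+2\lambda Mz(1-s)\le Ct^{-60}.$$

There are $N_sR/2$ nodes in $U$, and $e^{2a}\le2$. The expected growth rate of $W_s$, divided by $W_s$, is thus at most

$$a'N_r+\lambda MN_r\,ze^{2a}+\tfrac12\lambda N_sR\,(e^{2a}-1)\le Ct^{-58}N_s .$$

Since $z^N\le W_1$, we obtain $\mathbb Ez^N\le\mathbb Ez^Y\exp(Ct^{-58}N_s)\le e^{k/4}$. ∎

By Jensen's inequality, $\mathbb En_-^N\ge1/\mathbb En_-^{-N}\ge e^{-k/4}$. Hence, given the states outside $U$,

$$\frac{d\mu}{d\mathbb P}\le e^{k/4}n_+^N. \tag{5}$$

A second use of Lemma 5 then yields

$$\mu(N>k)\le e^{-k/2},\qquad \mu\big(n_-^{-N}\big)\le e^{k/2}. \tag{6}$$

## V. The extended phase

Given a collection of closed loops, call a segment *clean* if none of its links lies on one of them. Call a cube *good* if at most $R^2/t$ of its segments are unclean, and *bad* otherwise. Unless stated otherwise, the collection consists of all closed loops of the configuration. Cubes outside $\Lambda$ are good.

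### A. Boundaries of bad regions

Group the cubes into nested boxes, aligned with the origin. A box of level $0$ is a cube, and a box of level $j$ consists of $100^3$ *children* of level $j-1$. A cube is *regular* if it is good. A larger box is regular if at most one of its children is irregular.

A *binary family* in a cube is that cube itself. In a larger box it is a union of binary families in two distinct children. A family in a box of level $j$ has $J=2^j$ cubes, and the box contains at most $10^{12J}$ families. Similar trees are standard in dependent percolation [11].

For a set $\mathcal G$ of cubes and a function $f$ on cubes, let $D_{\mathcal G}(f)$ be the sum of $(f(X)-f(X'))^2$ over adjacent pairs in $\mathcal G$. We say that a set $\mathcal X\subset\mathcal G$ of $J$ cubes is *grounded* in $\mathcal G$ if

$$\Big(\sum_{X\in\mathcal X}f(X)\Big)^2\le C_0\,J\,D_{\mathcal G}(f) \tag{7}$$

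for every finitely supported $f$. This property is preserved when $\mathcal G$ is enlarged.

**Lemma 6.** *The absolute constant $C_0$ can be chosen so that the following holds. If a cube $X_0$ is bad, then some box containing $X_0$ has a binary family $\mathcal X$ of bad cubes that is grounded in the union of $\mathcal X$ and the good cubes.*

*Proof. Averages.* In each regular box $B$ of positive level, mark one child, taking the irregular one if there is one. Define $f(B)$ recursively as the mean of $f$ over the $99^3$ children that differ from the marked child in all three coordinates. Let $D_i$ be the sum of $(f(B)-f(B'))^2$ over adjacent regular boxes of level $i$.

Suppose that $B$ and $B'$ are regular, and adjacent in the first direction. Choose children $u$ of $B$ and $u'$ of $B'$ independently and uniformly from the sets just described. Join them by the three straight legs

$$u\to(u_1,u_2',u_3)\to(u_1',u_2',u_3)\to u'.$$

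This path avoids both marked children and has at most 400 steps. It uses any given step with probability at most $99^{-2}$. Each step lies in $B\cup B'$ for at most six pairs, so Cauchy–Schwarz gives

$$D_i\le\frac{2400}{99^2}D_{i-1}\le\frac14D_{i-1}. \tag{8}$$

*Choice of family.* All sufficiently large boxes containing $X_0$ are regular. Let $B_j$, of level $j$, be the largest one that is not. Its parent is regular, so it has a regular adjacent sibling $B_j'$.

We claim that an irregular box $B$ of positive level, adjacent to a regular box $B'$, has two irregular children that are adjacent to the set $\mathcal C$. Here $\mathcal C$ consists of the regular children of $B$ and $B'$ that can be joined to those of $B'$ through regular children.

Suppose instead that, apart from one child $Y$, every child of $B$ adjacent to $\mathcal C$ is regular. Then $\mathcal C$ enters $B\setminus Y$ through the common face. It fills $B\setminus Y$, because this set is connected. So $B$ is regular, and the claim follows.

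Select two such children, assign to each an adjacent partner in $\mathcal C$, and repeat the construction with these pairs. Starting from $(B_j,B_j')$, we obtain a binary family $\mathcal X$ of $J=2^j$ bad cubes.

*Grounding.* For $X\in\mathcal X$, let $B_i'$ be the partner of its ancestor of level $i$. Then

$$f(X)=[f(X)-f(B_0')]+\sum_{i=1}^j[f(B'_{i-1})-f(B'_i)]+f(B_j').$$

Write $D=D_{\mathcal G}(f)$, where $\mathcal G$ is the union in the statement, so that $D_0\le D$. Summed over $X$, the first term has modulus at most $(JD)^{1/2}$.

The term with index $i$ is at most $C$ times the square root of the part of $D_{i-1}$ lying in $B_i\cup B_i'$, where $B_i$ is the ancestor of $X$. There are $2^{j-i}$ such ancestors, each with $2^i$ selected cubes. Each term of $D_{i-1}$ is used by at most seven of them. By (8), the total contribution is at most

$$C\,2^i\,2^{(j-i)/2}D_{i-1}^{1/2}\le C\,2^{-i/2}(JD)^{1/2}.$$

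Finally, all ancestors of $B_j'$ are regular, and their averages tend to zero. Telescoping along them gives $|f(B_j')|\le C\sum_{i\ge j}D_i^{1/2}\le C2^{-j}D^{1/2}$. Adding the three contributions proves (7). ∎

### B. Return probabilities

Fix a set $\mathcal X$ of $J$ cubes in $\Lambda$. Let $U$ be the union of these cubes and their neighbours in $\Lambda$.

For an odd residue $c$ modulo $2m$ and $1\le j\le R$, take the $j$th link of every segment in $\mathcal X$ whose two transverse coordinates sum to $c$ modulo $2m$. We call the result a *test set* $T$. The $mR$ test sets partition the links of $\mathcal X$, and each has size

$$|T|=\tfrac32JR^2t^{-40}.$$

Let $\mathcal H$ be a collection of link-disjoint closed loops in $\Lambda$. Call a node *free* if $\mathcal H$ does not visit it. Consider the Markov chain on links outside $\mathcal H$ that turns with probability $q$ at free nodes, follows the one remaining route at other nodes, and stops on leaving $\Lambda$.

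Let $\phi(x)$ be the probability that the chain started at $x$ visits $T$. Let $\psi(x)$ be the probability that it does so at a positive time. We set $\phi=0$ on links with head outside $\Lambda$.

**Lemma 7.** *Suppose that $\mathcal H$ avoids $U$, and that $\mathcal X$ is grounded in the set of cubes that are good for $\mathcal H$. Then $\sum_{a\in T}\psi(a)\le Ct^{-17}|T|$.*

*Proof. Energy.* At a free node $v$ of $\Lambda$ put $\Delta_v=\phi(o)-\phi(o')$, and set $\Delta_v=0$ at all other nodes. At a free node,

$$\psi(i)^2+\psi(i')^2=\phi(o)^2+\phi(o')^2-2pq\,\Delta_v^2.$$

At a node with one remaining route, $\psi(i)=\phi(o)$. We sum over nodes and use $\phi=\psi$ off $T$, obtaining $2pq\sum_v\Delta_v^2\le|T|$.

For a clean segment $I$, let $\phi_I$ be the value of $\phi$ on its first link, and put

$$\omega_I=q\sum_{v\in I}|\Delta_v|+\mathbf 1\{I\cap T\ne\emptyset\}.$$

Set $\phi_I=\omega_I=0$ on unclean segments. Each straight step changes $\phi$ by at most $q|\Delta_v|$, apart from a jump of at most one after a link of $T$. So, for a clean segment $I$ in $\Lambda$, $\phi$ is within $\omega_I$ of $\phi_I$ on all of $I$. The same holds on the next link of the line, provided that link is not in $\mathcal H$. In particular, clean segments crossing at $v$ satisfy

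$$|\phi_I-\phi_{I'}|\le\omega_I+|\Delta_v|+\omega_{I'}.$$

Define $\mathcal E(X)=\sum_{I\subset X}\omega_I^2+R^{-1}\sum_{v\in X}\Delta_v^2$. Cauchy–Schwarz and $t^2\le qR\le2t^2$ give

$$\sum_X\mathcal E(X)\le Ct^2|T|. \tag{9}$$

*Passage to cubes.* Let $f(X)$ be a median of $\phi_I$ over the segments of $X$. We claim that, for adjacent good cubes $X,X'$ and for cubes $X''\subset U$,

$$(f(X)-f(X'))^2\le C\,\frac{\mathcal E(X)+\mathcal E(X')}{R^2},\qquad\sum_{I\subset X''}(\phi_I-f(X''))^2\le C\,\mathcal E(X''). \tag{10}$$

To see this, arrange six types of coordinate in the cyclic order

$$x\text{ even},\quad y\text{ odd},\quad z\text{ even},\quad x\text{ odd},\quad y\text{ even},\quad z\text{ odd}.$$

Each type takes $R/2$ values in a cube. Segments are labelled by pairs $(c_i,c_{i+1})$ of consecutive types, giving one family for each of the six directions. The segment $(c_i,c_{i+1})$ crosses every segment $(c_{i+1},c_{i+2})$.

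We may assume that $X\subset\Lambda$. Number the types so that the family $(c_0,c_1)$ points from $X$ into $X'$. Choose the $c_i$ independently and uniformly, in $X$ for $i\le1$ and in $X'$ for $i\ge0$; the two prescriptions agree for $i=0,1$. Choose $j$ uniformly in $\{-7,\dots,-2\}$ and $j'$ uniformly in $\{2,\dots,7\}$.

Follow consecutive pairs from $I=(c_j,c_{j+1})$ to $(c_0,c_1)$ in $X$, continue along that line into $X'$, and proceed to $I'=(c_{j'},c_{j'+1})$. The endpoints are independent uniform segments of the two cubes. The path has at most 16 segments, each uniform in its family. It is therefore entirely clean with probability at least $1-64/t\ge7/8$.

By the definition of a median, $|\phi_I-\phi_{I'}|\ge|f(X)-f(X')|$ with probability at least $1/4$. So with probability at least $1/8$ this inequality holds and the path is clean. On the other hand, the mean square increment of each step, restricted to clean segments, is at most $C(\mathcal E(X)+\mathcal E(X'))/R^2$. This proves the first bound in (10).

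For the second, use the same path within the entirely clean cube $X''$. The mean of $(\phi_I-f(X''))^2$ is at most twice the mean of $(\phi_I-\phi_{I'})^2$, and the bound follows.

*Return to $T$.* By (9) and (10), the energy of $f$ on the good cubes is at most $Ct^2J/m$. Grounding gives $\sum_{X\in\mathcal X}f(X)\le CJt/\sqrt m$. Comparison with adjacent cubes, using Cauchy–Schwarz, gives the same bound for $\sum_{X\subset U}f(X)$. Using (9) and (10) once more,

$$\sum_{I\subset U}(\phi_I+\omega_I)\le CJR^2t/\sqrt m. \tag{11}$$

Start the chain at $a\in T$. Until it turns or leaves $\Lambda$, the first $R$ nodes on its line are in $U$ and so are free. It cannot meet $T$ on this line before passing all of them, which has probability $p^R$. It turns at any one of them with probability at most $q$. If it turns onto the line of a segment $I$, it subsequently visits $T$ with probability at most $\phi_I+\omega_I$.

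These stretches of $R$ nodes are disjoint for different $a$ on the same line. Each segment is crossed by at most $R/m$ lines that carry links of $T$. Hence

$$\sum_{a\in T}\psi(a)\le p^R|T|+\frac{qR}{m}\sum_{I\subset U}(\phi_I+\omega_I)\le\Big(e^{-t^2}+\frac{Ct^3}{\sqrt m}\Big)|T|.$$

Since $m=t^{40}$, the lemma follows. ∎

### C. Open boundaries

Keep $\mathcal X$ and $U$ as above, and $N$ and $k$ as in Sec. IV. Let $E(\mathcal X)$ be the event that every cube of $\mathcal X$ is bad, and that $\mathcal X$ is grounded in the union of $\mathcal X$ and the good cubes.

**Lemma 8.** $\mu(E(\mathcal X))\le3e^{-k/2}$.

*Proof.* By (6), we may restrict to $N\le k$ at a cost $e^{-k/2}$.

*Density of closed loops.* Call a segment *cramped* if it has a run of fewer than $\ell=Rt^{-6}$ links. Under $\mathbb P$ this has probability at most $R\ell q^2+2\ell q\le5t^{-2}$, independently for parallel segments. A binomial tail bound in each of the three directions shows that $\mathcal X$ has $JR^2/(2t)$ or more cramped segments with $\mathbb P$-probability at most $3e^{-JR^2/(6t)}$. By (5), on $\{N\le k\}$ this event has $\mu$-probability at most $e^{-k/2}$, and we discard it.

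On what remains of $E(\mathcal X)$, at least $JR^2/(2t)$ segments are unclean and not cramped. Each has at least $\ell$ links on closed loops. So a fraction at least $t^{-8}$ of the links of $\mathcal X$ lie on closed loops. Some test set $T$ therefore has at least

$$\alpha=\lceil t^{-8}|T|\rceil\ge t^9k$$

links on closed loops.

*Marking the loops.* Choose a set $S$ of links in $U$, one from each closed loop that meets $U$. Then $|S|\le k$, and the number of possible sets $S$ is at most

$$(11eJR^3/k)^k\le e^{2tk}.$$

Fix $S$ and $T$, put $Q=S\cup T$, and let $\mathcal H$ be the collection of closed loops that avoid $Q$. On the event under consideration, $\mathcal H$ avoids $U$. Cubes that were good remain good for $\mathcal H$, and those of $\mathcal X$ become good. Thus $\mathcal H$ satisfies the hypotheses of Lemma 7.

Let $\mu^Q$ be the model in which loops meeting $Q$ have weight one and the other weights are unchanged. Applying (6) to $\mu^Q$, with Jensen's inequality, gives

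$$\frac{d\mu}{d\mu^Q}\le n_+^N\,\mu^Q\big(n_-^{-N}\big)\le e^{2tk}\qquad\text{on }\{N\le k\}.$$

Under $\mu^Q$, condition on $\mathcal H$. Delete its links, and cut each link of $Q$ into a sink followed by a source. The free nodes keep their probabilities $p$ and $q$, and the only constraint is that the cut network has no closed loop. The conditional law is therefore exactly $\mathbb P_0$.

*Applying negative correlation.* Let $F$ be the indicator of the sinks in $Q$. Suppose that $\mathcal H$ satisfies the hypotheses of Lemma 7. That lemma controls the chain's exits in $T$, and the sum rule in (3) controls its exits in $S$, so

$$\sum_{a\in T}(GF)(a)\le\sum_{a\in T}\psi(a)+|S|\le Ct^{-17}|T|.$$

If $a\in T$ lies on a closed loop of the uncut configuration, then $F(\sigma(a))=1$. By Lemma 4 and the inequality of arithmetic and geometric means, the conditional probability that at least $\alpha$ links of $T$ lie on closed loops is at most

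$$\binom{|T|}{\alpha}\Big(\frac{Ct^{-17}|T|}{\alpha}\Big)^{\alpha}\le(C/t)^\alpha\le e^{-\alpha}.$$

Summing over $T$ and $S$, and returning to $\mu$, gives $mR\,e^{4tk-\alpha}\le e^{-k/2}$. ∎

*Proof of Proposition 2.* By Lemmas 6 and 8, any cube is bad with probability at most

$$\sum_{J=1,2,4,\dots}10^{12J}\cdot3\exp\big(-\tfrac12JR^2t^{-57}\big)\le\frac1{3t}.$$

In a good cube, at most a fraction $2/(3t)$ of the links lie on closed loops. Adding the two bounds proves the proposition. ∎

### D. Periodic boundaries

*Proof of Theorem 1(a).* We may assume $L>R$. For $0\le s\le1/r$, multiply the weight of each loop of length at most $r$ by $e^{s|\gamma|}\le e$. The new weights satisfy the hypotheses of Proposition 2, with $\nu=e\max(n,n^{-1})$.

Let $Z_{\rm per}(s)$ be the $\mathbb P$-expectation of the product of these weights on the torus. Let $Z_{\rm op}(s)$ be the same quantity for the closed loops in an open box inside the torus, whose side is a multiple of $R$ in $[L-R,L)$. At most $5RL^2$ links have their head outside this box, so at most that many loops fail to lie inside it. Hence

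$$\ln\frac{Z_{\rm per}(1/r)}{Z_{\rm per}(0)}\le\ln\frac{Z_{\rm op}(1/r)}{Z_{\rm op}(0)}+5RL^2\ln\nu .$$

Proposition 2 bounds $d\ln Z_{\rm op}/ds$ by $3L^3/(2t)$. By Jensen's inequality, the left side is at least $1/r$ times the mean number of links on loops of length at most $r$. Dividing by the number $3L^3/2$ of links bounds their mean fraction by $1/t+4rR\ln\nu/L$. ∎

## VI. The short-loop phase

*Proof of Theorem 1(b).* We use a Peierls argument. When every node is a turn, all loops are hexagons. Regard the hexagons as the vertices of a graph of degree six whose edges are the nodes.

In a general configuration, consider the cluster of hexagons joined by straight nodes to the hexagon of a given link. Suppose that it has $s$ hexagons and $b$ straight nodes, so that $s\le b+1$. Its $6s$ links form some number $\kappa\ge1$ of loops. Changing the $b$ nodes to turns replaces these loops by $s$ hexagons and affects no others. The probability of a specified cluster is therefore at most $(p/q)^bn^{\kappa-s}$.

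For $n\le1$ this is at most $(p/qn)^b$.

For $n\ge1$ we need an upper bound on $\kappa$. Parallel lines in a coordinate plane all point the same way. So a loop that does not wind around the torus must use all six directions, and makes at least six turns. A loop that winds has length at least $L$. In either case, a loop with $j$ straight passages has length at least $6+(1-6/L)j$. The cluster contains $2b$ straight passages, and so

$$\kappa\le s-\frac b3+\frac{2b}L .$$

In both cases the hypothesis bounds the probability of a specified cluster by $39^{-b}$ when $L$ is large. There are at most $36^b$ clusters with $b$ straight nodes, since each can be traced by a walk of $2b$ steps. The loop through the given link has length at most $6(b+1)$, and the exponential tail follows. ∎

In a field $h\ge0$, and for $n\ge2$, the weights obey $ne^{-h|\gamma|}\le w(\gamma)\le n$. The bound for a cluster is then multiplied by at most $e^{6h(b+1)}$, so the tail estimate is uniform for small $h$. Equation (2) gives $\mathcal M_L(h)\le h\langle|\gamma|\rangle=O(h)$, uniformly in large $L$.

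## VII. Concluding remarks

We have shown that the K-lattice loop model has a short-loop phase and an extended phase at every positive fugacity. For integer $n\ge2$ they are distinguished by the order parameter of the $CP^{n-1}$ model. This establishes the two-phase structure proposed for this lattice in Ref. [1].

Several questions remain. First, our bounds place the boundary of the extended phase at large $n$ between $1-p\sim n^{-1}$, up to logarithms, and $1-p\sim n^{-1/3}$. Heuristically, a walk with mean free path $1/q$ closes with probability of order $q^2$, which suggests the scale $n^{-1/2}$. We have not proved this. Only Lemma 5 uses the smallness of $nq$; the rest of the argument needs just $\ln\nu=O(t)$.

Second, on the torus we show that most links lie on loops of length at least of order $L$, whereas the expected length is of order $L^3$. The methods of Ref. [8] may help to close this gap.

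Third, our argument does not determine the order of the transition or show that it is unique, and it does not cover the L lattice of Ref. [1]. Lemmas 3 and 4 do apply to that lattice, but a replacement is needed for the small parameter $q$.
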